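# Finite Representability of Relation Algebras: Undecidability via Local Dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite relation algebra prescribes which coloured triangles may, and must, occur in an edge-colouring of a complete graph. Hirsch and Hodkinson proved that the existence of such a colouring, called a representation, is undecidable. The corresponding question for colourings of *finite* graphs, the finite representation problem, has remained open.

We show that this problem is undecidable, even for algebras that are symmetric, integral and known to be representable. From a polynomial we compute an algebra that has a representation over a finite cyclic group if the polynomial has an integer root, and no finite representation otherwise. The proof is phrased in terms of teams, following the local treatment of dependence and inclusion by Grädel and Pützstück. We further show that every recursively enumerable set of integers $n\ge 3$ is the set of class sizes of an equivalence element in the finite representations of a single algebra.

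## 1 Introduction

Relation algebras go back to Tarski's calculus of binary relations [13]. Their axioms describe the Boolean operations together with composition, converse and identity. An algebra is *representable* if it is isomorphic to an algebra of actual relations on some set, and *finitely representable* if this set can be chosen finite. Both properties are hard to recognise, even when the algebra is finite. The following results mark what is known.

- Lyndon found finite algebras without a representation [10], and algebras whose representability is equivalent to the existence of a projective plane of a given order [11].
- Hirsch and Hodkinson proved that representability of finite relation algebras is undecidable [5]. Their reduction uses tilings of the plane and produces infinite representations.
- Hirsch and Jackson proved that finite representability is undecidable in many signatures without converse, such as Boolean monoids and lattice-ordered monoids [8].

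For relation algebras themselves, the decidability of finite representability has been left open; see [6, 7, 8]. The closest result in finite model theory is due to Grohe [4]. For $k\geq3$, the size of the smallest finite model of a complete $k$-variable theory has no recursive bound in terms of its number of types. Relation algebras correspond to $k=3$ and binary vocabularies. We have not examined whether Grohe's construction can be brought into this form, and we make no use of it.

Our formulation in terms of teams comes from dependence logic. Building on Baltag and van Benthem [2], Grädel and Pützstück [3] study *local* dependence and inclusion atoms, which are evaluated at a single assignment of a fixed team. Assignments can then be regarded as points, linked by agreement on variables, and each such atom compares the current point with just one other point. Their undecidability proof combines a dependence atom with rules that copy one value while keeping others, and thereby force a Cartesian product into the team.

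In this paper we prove, in this language, that the finite representation problem is undecidable. A local atom needs only two of the three corners of a triangle, so the third corner is free to name the team. Copy rules force a Cartesian product, and local atoms then impose polynomial equations on the sizes of its factors. We reduce from Hilbert's Tenth Problem, whereas [3] reduces from the Kahr class.

Expressing equations by bijections is a familiar device. The difficulty here is that all edges of the same colour must lie on exactly the same kinds of triangles, according to a table computed without knowing a solution. We achieve this by joining many copies of the product through randomly chosen teams. Random colourings have been used to construct representations before, for instance in [1, 9].

The resulting algebras are symmetric and integral, and their finite representations can be taken over cyclic groups. Hence the problem stays undecidable under all these restrictions.

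## 2 Relation algebras and local properties of teams

### 2.1 Relation algebras as colouring problems

A relation algebra is *integral* if its identity element is an atom, and *symmetric* if every element is its own converse. Finite algebras of this kind have a simple combinatorial description.

**Definition 1.** A *table* consists of a finite set $\mathrm{At}$ of atoms, an atom $1'$, and a set $\Delta\subseteq \mathrm{At}^3$ that is closed under permuting coordinates, such that $(1',a,b)\in\Delta$ if, and only if, $a=b$.

A *representation* on a non-empty set $B$ is a symmetric map $\lambda:B\times B\to\mathrm{At}$ that takes the value $1'$ exactly on the diagonal and satisfies, for all $x,y\in B$ and $a,b\in \mathrm{At}$,
$$
(\lambda(x,y),a,b)\in\Delta\quad\Longleftrightarrow\quad \text{there is } z\in B \text{ with } \lambda(x,z)=a \text{ and } \lambda(z,y)=b. \tag{R}
$$
It is a representation *over the abelian group* $B$ if $\lambda(x,y)$ depends only on $y-x$.

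The *algebra of a table* is the power set of $\mathrm{At}$, with identity $\{1'\}$, trivial converse, and composition
$$
A\,;A'=\{b : (a,a',b)\in\Delta \text{ for some } a\in A,\ a'\in A'\}.
$$

Definition 1 agrees with the usual notion of representation (cf. [6]). Indeed, (R) with $x=y$ shows that $\lambda$ is surjective. So $A\mapsto\lambda^{-1}(A)$ embeds the algebra into the algebra of all relations on $B$, and in particular it is a symmetric integral relation algebra. Conversely, given an isomorphism onto an algebra of relations, restrict it to one class of the unit and label each pair by the atom that contains it.

### 2.2 Teams that witness an equation

Let $V$ be a finite non-empty set of variables. Each $v\in V$ has its own set of values $D_v$, and throughout this subsection $|D_v|\ge3$. For $X\subseteq V$ we put $D_X=\prod_{v\in X}D_v$, so that $D_\emptyset$ is a singleton. The elements of $D=D_V$ are *assignments*, and the subsets of $D$ are *teams*.

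For possibly partial assignments $s,t$, let $\mathrm{agr}(s,t)$ be the set of variables on which both are defined and equal. Three subsets of $V$ are *compatible on* $X$ if no variable of $X$ belongs to exactly two of them.

**Lemma 2.** *Let $s,r\in D_X$ and $U,U'\subseteq V$. There is $t\in D_X$ with $\mathrm{agr}(s,t)=U\cap X$ and $\mathrm{agr}(t,r)=U'\cap X$ if, and only if, $\mathrm{agr}(s,r),U,U'$ are compatible on $X$.*

*Proof.* Necessity is the transitivity of equality. For sufficiency, put $t(v)=s(v)$ if $v\in U$, put $t(v)=r(v)$ if $v\in U'$, and otherwise choose a value different from both. By compatibility, $s(v)=r(v)$ if $v$ lies in both $U$ and $U'$, and $s(v)\neq r(v)$ if it lies in exactly one. So $t$ is well defined and has the required agreement sets. ∎

**Definition 3.** A *counting equation* $E$ has the form
$$
c=\sum_{j=1}^m\ \prod_{v\in X_j}v ,
$$
where $c\in V$ and $X_1,\dots,X_m\subseteq V\setminus\{c\}$. The sets $X_j$ may repeat and may be empty, but they are not all empty. A *witness* for $E$ is a bijection
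$$
g:D_c\to\{(j,r): 1\le j\le m,\ r\in D_{X_j}\}.
$$

If all $D_v$ are finite, a witness exists precisely when the numbers $|D_v|$ satisfy $E$. If all $D_v$ are countably infinite, a witness always exists.

A witness can be viewed as the family of teams $T_j=\{s\in D: g(s(c))=(j,s{\restriction}X_j)\}$. In $T_j$, the variable $c$ and the set $X_j$ depend on each other, and every value of $X_j$ occurs. Moreover, every value of $c$ occurs in exactly one $T_j$. We now record how these teams look from a single assignment.

**Definition 4.** A *local type* of $E$ is a triple $(E,j,Y)$ with $1\le j\le m$ and $Y\subseteq X_j$. Given a witness $g$, the local type of $s\in D$ is
$$
\mathrm{tp}_g(s)=(E,j,\mathrm{agr}(s,r)),\qquad\text{where } g(s(c))=(j,r).
$$
The maps $\mathrm{tp}_g$ are called *typings*.

Thus $j$ is determined by the local inclusion $s(c)\in T_j(c)$, and $Y$ lists those $v\in X_j$ for which $s(c,v)\in T_j(c,v)$.

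**Example 5.** Consider $c=v+1$, with $X_1=\{v\}$ and $X_2=\emptyset$. Write $\bullet$, $\circ$ and $*$ for the local types $(E,1,\{v\})$, $(E,1,\emptyset)$ and $(E,2,\emptyset)$. One typing is the following.

| | $c=0$ | $c=1$ | $c=2$ | $c=3$ |
|---|---|---|---|---|
| $v=0$ | $\bullet$ | $\circ$ | $\circ$ | $*$ |
| $v=1$ | $\circ$ | $\bullet$ | $\circ$ | $*$ |
| $v=2$ | $\circ$ | $\circ$ | $\bullet$ | $*$ |

The symbol of a cell determines which symbols occur elsewhere in its row, elsewhere in its column, and outside both. These rules are the same for every larger solution of the equation.

The next definition states such rules for an arbitrary counting equation.

**Definition 6.** Let $U\subseteq V$, and let $a=(E,j,Y)$ and $b=(E,j',Y')$ be local types of the same equation, with left-hand side $c$. The triple $(U,a,b)$ is *admissible* if one of the following holds:

- **(A1)** $c\in U$, $j=j'$, and $U,Y,Y'$ are compatible on $X_j$;
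- **(A2)** $c\notin U$, and either $j\ne j'$ or $X_j\not\subseteq U\cap Y\cap Y'$.

Admissibility is symmetric in $a$ and $b$, and $(V,a,b)$ is admissible exactly when $a=b$.

**Lemma 7.** *Let $g$ be a witness for $E$, let $\mathrm{tp}_g(s)=a$, let $U\subseteq V$, and let $b$ be a local type of $E$. There is $t\in D$ with $\mathrm{agr}(s,t)=U$ and $\mathrm{tp}_g(t)=b$ if, and only if, $(U,a,b)$ is admissible.*

*Proof.* Write $g(s(c))=(j,r)$, $a=(E,j,Y)$ and $b=(E,j',Y')$.

Suppose that $t$ exists, and let $g(t(c))=(j',r')$. If $c\in U$, then $(j',r')=(j,r)$, and Lemma 2 gives (A1). If $c\notin U$, then $(j',r')\ne(j,r)$. This gives (A2), because $j=j'$ and $X_j\subseteq U\cap Y\cap Y'$ would make $r,s,t,r'$ all agree on $X_j$.

Conversely, assume (A1). Define $t$ on $X_j$ by Lemma 2. On the remaining variables, let it agree with $s$ exactly on those in $U$. Then $t(c)=s(c)$, and $t$ has type $b$.

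Now assume (A2). It suffices to choose $t$ on $V\setminus\{c\}$ and $r'\in D_{X_{j'}}$ such that
$$
\mathrm{agr}(s,t)=U,\qquad \mathrm{agr}(t,r')=Y',\qquad (j',r')\neq(j,r),
$$
since we can then put $t(c)=g^{-1}(j',r')\ne s(c)$. The first two conditions can be met separately for each variable. The third is automatic unless $j=j'$. In that case fix $v\in X_j\setminus(U\cap Y\cap Y')$, and ensure $r'(v)\ne r(v)$ as follows.

1. If $v\notin Y'$, choose $t(v)$ according to $U$, and then $r'(v)\notin\{t(v),r(v)\}$.
2. If $v\in Y'\setminus U$, choose $r'(v)=t(v)\notin\{s(v),r(v)\}$.
3. If $v\in Y'\cap U$, then $v\notin Y$, so $r'(v)=t(v)=s(v)\neq r(v)$. ∎

Let $\pi=(\pi_v)_{v\in V}$ be a family of permutations of the sets $D_v$, acting coordinatewise. If $g$ is a witness, we obtain another witness $g'$ by putting $g'(d)=(j,\pi^{-1}r)$ whenever $g(\pi_c d)=(j,r)$. It satisfies $\mathrm{tp}_{g'}=\mathrm{tp}_g\circ\pi$. Hence *typings are closed under coordinatewise permutations*.

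**Lemma 8.** *Suppose that $E$ has a witness. Let $s,t\in D$, and let $a,b$ be local types of $E$ such that $(\mathrm{agr}(s,t),a,b)$ is admissible. Then some typing $\tau$ has $\tau(s)=a$ and $\tau(t)=b$. In particular, every local type of $E$ is taken at $s$ by some typing.*

*Proof.* Let $g$ be a witness and $a=(E,j,Y)$. Choose $r\in D_{X_j}$, and then $s_0\in D$ with $s_0(c)=g^{-1}(j,r)$ and $\mathrm{agr}(s_0,r)=Y$. So $s_0$ has type $a$. Lemma 7 gives $t_0$ of type $b$ with $\mathrm{agr}(s_0,t_0)=\mathrm{agr}(s,t)$. Some coordinatewise permutation $\pi$ maps $(s,t)$ to $(s_0,t_0)$, and we take $\tau=\mathrm{tp}_g\circ\pi$. The last statement is the case $s=t$, $a=b$. ∎

### 2.3 The algebra of a system of equations

**Definition 9.** Let $\Sigma$ be a finite non-empty set of counting equations over $V$. The table $\Delta_\Sigma$ has two kinds of atoms. The *inner* atoms are the subsets of $V$, with $1'=V$. The *outer* atoms are the local types of the equations in $\Sigma$. The table consists of all permutations of the following triples:

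- **(T1)** three inner atoms that are compatible on $V$;
- **(T2)** an admissible triple $(U,a,b)$;
- **(T3)** any three outer atoms.

We write $\mathfrak A_\Sigma$ for the algebra of this table.

The condition on $1'$ in Definition 1 holds, and the table is computable from $\Sigma$. It does not refer to any sets of values.

## 3 Representations and solutions

By a *solution* of $\Sigma$ we always mean a solution $(n_v)_{v\in V}$ in integers $n_v\ge3$.

### 3.1 From representations to solutions

Let $\lambda$ be a representation of $\Delta_\Sigma$. No triple in the table has exactly two inner atoms, so the pairs with an inner label form an equivalence relation. We call its classes *layers*.

Fix a layer $\Lambda$. By (T1), the condition $v\in\lambda(x,y)$ defines an equivalence relation on $\Lambda$, for each variable $v$. Let $D_v$ be the set of its classes. A point $x\in\Lambda$ determines the assignment that sends each $v$ to the class of $x$. Since $V=1'$, different points determine different assignments. We may therefore regard $\Lambda$ as a team $\Lambda\subseteq D$ on which $\lambda(s,t)=\mathrm{agr}(s,t)$.

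**Proposition 10.** *For every layer $\Lambda$ of a finite representation of $\Delta_\Sigma$, we have $\Lambda=D$, and $(|D_v|)_{v\in V}$ is a solution of $\Sigma$.*

*Proof.* We establish two claims.

*Claim 1. The team $\Lambda$ is the full Cartesian product $D$, and $|D_v|\ge3$ for all $v$.*

Let $s,t\in\Lambda$, put $U=\mathrm{agr}(s,t)$, and let $v\notin U$. The sets $U$, $V\setminus\{v\}$ and $U\cup\{v\}$ are compatible on $V$. By (R), some point of $\Lambda$ agrees with $t$ on $v$ and with $s$ on all other variables. So we may copy the value of any variable from one assignment of $\Lambda$ into another, keeping the rest, without leaving $\Lambda$. Every element of $D_v$ occurs in $\Lambda$, so any element of $D$ is reached in at most $|V|$ such steps.

The triples $(V,\emptyset,\emptyset)$ and $(\emptyset,\emptyset,\emptyset)$ yield three assignments that pairwise differ on every variable. This proves Claim 1.

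*Claim 2. Every $E\in\Sigma$ has a witness over $(D_v)_{v\in V}$.*

Choose $s_0\in\Lambda$ and a local type $a$ of $E$. The triple $(V,a,a)$ gives a point $z$ with $\lambda(z,s_0)=a$. This point lies outside $\Lambda$, and by (T2) all labels $\lambda(z,s)$ with $s\in\Lambda$ are local types of $E$. The teams named by $z$ are
$$
T_j=\{s\in\Lambda:\lambda(z,s)=(E,j,X_j)\}.
$$

Let $s\in T_j$ and $t\in T_{j'}$. Admissibility of the triangle $s,t,z$ says that
$$
s(c)=t(c)\quad\Longleftrightarrow\quad j=j'\ \text{ and }\ s{\restriction}X_j=t{\restriction}X_j .
$$
These are the required dependencies. They show that the rule $g(s(c))=(j,s{\restriction}X_j)$, for $s\in T_j$, defines an injective partial function.

To see that $g$ is total, let $s\in\Lambda$ and $\lambda(z,s)=(E,j,Y)$. The triple
$$
\bigl(Y\cup\{c\},\ (E,j,Y),\ (E,j,X_j)\bigr)
$$
satisfies (A1). By (R), there is $t\in T_j$ with $t(c)=s(c)$.

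To see that $g$ is surjective, let $r'\in D_{X_{j'}}$. By Claim 1, some $s\in\Lambda$ extends $r'$. If $s\in T_{j'}$, we are done. Otherwise the triple
$$
\bigl(X_{j'},\ \lambda(z,s),\ (E,j',X_{j'})\bigr)
$$
satisfies (A2). By (R), some $t\in T_{j'}$ agrees with $s$ on $X_{j'}$, and then $g(t(c))=(j',r')$. This proves Claim 2.

Since the sets $D_v$ are finite, their sizes form a solution. ∎

### 3.2 From solutions to representations

Let each $D_v$ be an abelian group with at least three elements, and assume that every equation of $\Sigma$ has a witness. Let $H$ be $\mathbb Z$, or $\mathbb Z_q$ with $q$ odd. The group $H$ will index the layers.

Suppose that for each $h\in H\setminus\{0\}$ we are given a typing $\tau_h$, for some equation of $\Sigma$, such that
$$
\tau_{-h}(s)=\tau_h(-s). \tag{1}
$$
Negation is a coordinatewise permutation and $h\neq -h$, so one typing can be chosen freely for each pair $\{h,-h\}$. On the group $D\times H$ define
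$$
\mu(s,h)=\begin{cases}\mathrm{agr}(0,s)&\text{if }h=0,\\ \tau_h(s)&\text{if }h\ne0,\end{cases}
\qquad\qquad \lambda(x,y)=\mu(y-x).
$$

A *requirement* is a tuple $(s,h,a,b)$ with $s\in D$, $h\in H$ and outer atoms $a,b$, such that either $h\ne0$ or $(\mathrm{agr}(0,s),a,b)$ is admissible. It is *met* if there is $k\in H\setminus\{0,-h\}$ with
$$
\tau_k(0)=a\qquad\text{and}\qquad\tau_{k+h}(s)=b .
$$

**Lemma 11.** *If all requirements are met, then $\lambda$ is a representation of $\Delta_\Sigma$ over $D\times H$, whose layers are the sets $D\times\{h\}$.*

*Proof.* By (1), $\lambda$ is symmetric, and it takes the value $V$ exactly on the diagonal. The inner labels occur exactly within the sets $D\times\{h\}$, where they are the agreement sets. A point $(u,k)$ with $k\ne h$ labels $D\times\{h\}$ by the map $s\mapsto\tau_{h-k}(s-u)$. This map is a typing, because translations are coordinatewise permutations.

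We first check that every triangle is in the table. Triangles within one layer satisfy (T1) by Lemma 2. Triangles that meet exactly two layers satisfy (T2) by Lemma 7. Triangles that meet three layers satisfy (T3).

For the other direction of (R), let $(\lambda(x,y),a,b)\in\Delta_\Sigma$. After a translation, $x=(0,0)$ and $y=(s,h)$. There are three cases.

1. *Both $a$ and $b$ are inner.* Then $h=0$, and Lemma 2 gives a suitable $z$ in the same layer.
2. *Exactly one of them is inner.* Then $h\ne0$. If $b$ is inner, apply Lemma 7 to the typing that $x$ induces on the layer of $y$. If $a$ is inner, exchange the roles of $x$ and $y$.
3. *Both are outer.* Then $(s,h,a,b)$ is a requirement. If $k$ meets it, take $z=(0,-k)$. ∎

**Proposition 12.**

1. *The table $\Delta_\Sigma$ always has a representation. Hence $\mathfrak A_\Sigma$ is a finite, symmetric, integral and representable relation algebra.*
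2. *If $(n_v)$ is a solution of $\Sigma$, then $\Delta_\Sigma$ has a representation over $\prod_{v}\mathbb Z_{n_v}\times\mathbb Z_q$ for every sufficiently large odd $q$. Each of its layers has $|D_v|=n_v$ for all $v$.*

*Proof.* For the first part, take $D_v=H=\mathbb Z$. There are countably many requirements, and we treat them in turn. For $(s,h,a,b)$, choose $k$ so large that $k$ and $k+h$ are positive and neither has a typing yet. Lemma 8 provides suitable typings: a single one if $h=0$, and two if $h\ne0$. At the end, choose the remaining typings with positive index arbitrarily, extend by (1), and apply Lemma 11.

For the second part, take $D_v=\mathbb Z_{n_v}$ and $H=\mathbb Z_q$. Every equation has a witness. Let $N$ be the total number of typings for equations of $\Sigma$, which does not depend on $q$. Choose $\tau_1,\dots,\tau_{(q-1)/2}$ independently and uniformly at random among these typings, and extend by (1). Then every $\tau_h$ is uniformly distributed.

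Fix a requirement $(s,h,a,b)$. If $h=0$, then by Lemma 8 each $k\in\{1,\dots,(q-1)/2\}$ meets it with probability at least $1/N$, and these events are independent.

Let $h\neq0$. For all but three values of $k$, the set $I_k=\{\pm k,\pm(k+h)\}$ consists of four non-zero elements. For such $k$, the typings $\tau_k$ and $\tau_{k+h}$ are independent. By Lemma 8, $k$ then meets the requirement with probability at least $1/N^2$. A set $I_{k'}$ intersects $I_k$ only if $k'$ or $k'+h$ lies in $I_k$, which holds for at most eight values of $k'$. So we can greedily select at least $(q-3)/8$ of these values $k$ with pairwise disjoint sets $I_k$. The corresponding events are independent.

The probability that some requirement is not met is therefore at most
$$
q\cdot|D|\cdot|\mathrm{At}|^2\cdot\bigl(1-N^{-2}\bigr)^{(q-3)/8}.
$$
This is less than $1$ for large $q$, and Lemma 11 applies. ∎

## 4 Undecidability

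### 4.1 The reduction

We use the theorem of Davis, Putnam, Robinson and Matiyasevich [12]. For every recursively enumerable set $W\subseteq\mathbb N$ there is a polynomial $P(w,\bar x)$ with integer coefficients such that, for all $n\in\mathbb N$, we have $n\in W$ if, and only if, $P(n,\bar x)$ has an integer root. In particular, the existence of integer roots is $\Sigma^0_1$-complete.

**Theorem 13.** *From a polynomial $P$ with integer coefficients one can compute a finite, symmetric, integral and representable relation algebra $\mathfrak A_P$ for which the following are equivalent:*

1. *$P$ has an integer root;*
2. *$\mathfrak A_P$ has a representation over a finite cyclic group;*
3. *$\mathfrak A_P$ has a representation on a finite set.*

*In particular, finite representability of finite relation algebras is undecidable, and indeed $\Sigma^0_1$-complete.*

*Proof.* We transform $P(x_1,\dots,x_k)$ into a system of counting equations in three steps.

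First, replace $P$ by
$$
\prod_{\varepsilon\in\{0,1\}^k}P(x_1-x_1'+\varepsilon_1,\ \dots,\ x_k-x_k'+\varepsilon_k).
$$
An integer root of this polynomial gives one of $P$. Conversely, an integer root of $P$ gives a root of this polynomial in *positive even* integers.

Second, replace each power $x^e$ in a monomial by a product $x^{(1)}\cdots x^{(e)}$ of copies of $x$, and add the equations $x^{(i)}-x^{(1)}=0$. This yields a system of multilinear equations $Q_l=0$ with the same two properties. Call its unknowns $y_1,y_2,\dots$.

Third, substitute $u_i-v_i$ for each $y_i$, using new variables. The polynomials remain multilinear. Write $Q_l=Q_l^+-Q_l^-$, where both parts are multilinear with non-negative coefficients. With further new variables $c_l,d_l$, let $\Sigma$ consist of the equations
$$
c_l=d_l+2+2Q_l^+\qquad\text{and}\qquad c_l=d_l+2+2Q_l^- .
$$
When coefficients are written as repeated summands, these are counting equations. Put $\mathfrak A_P=\mathfrak A_\Sigma$. By Proposition 12, it is an algebra of the required kind.

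The implication (2) ⇒ (3) is trivial. For (3) ⇒ (1), Proposition 10 gives a solution of $\Sigma$. It satisfies $Q_l^+=Q_l^-$ for all $l$, and so yields an integer root of $P$.

For (1) ⇒ (2), we construct a solution whose entries are pairwise coprime. We use the following observation. *For every $M\geq1$ and every positive even $\delta$, there is $n\ge3$ such that $n$ and $n+\delta$ are coprime to each other and to $M$.* Indeed, modulo each prime dividing $M\delta$ there is a residue different from $0$ and $-\delta$; for the prime $2$ this holds because $\delta$ is even. Choose $n\geq 3$ with these residues by the Chinese Remainder Theorem. A common prime factor of $n$ and $n+\delta$ would divide $\delta$, so there is none.

Now take positive even values $y_i$ with all $Q_l=0$. Apply the observation repeatedly, each time with $M$ the product of the numbers chosen so far. First choose the pairs $(v_i,u_i)$, with difference $y_i$. Then choose the pairs $(d_l,c_l)$, with difference $2+2Q_l^+=2+2Q_l^-$. The result is a solution $(n_v)$ with pairwise coprime entries. For a sufficiently large prime $q$, the group $\prod_v\mathbb Z_{n_v}\times\mathbb Z_q$ is cyclic, and Proposition 12 gives a representation over it.

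Finally, finite representability is recursively enumerable, by searching through all finite candidates. ∎

**Corollary 14.** *Let $\mathcal C$ be a class of finitely representable relation algebras that contains all algebras representable over a finite cyclic group. Then membership in $\mathcal C$ is undecidable for finite symmetric integral relation algebras.*

*Proof.* By Theorem 13, $\mathfrak A_P\in\mathcal C$ if, and only if, $P$ has an integer root. ∎

This covers representability over finite groups, over finite abelian groups, and over finite cyclic groups.

### 4.2 The size of finite representations

**Corollary 15.** *There is no computable function $f$ such that every finitely representable symmetric integral relation algebra with $n$ atoms has a representation on at most $f(n)$ points.*

*Proof.* Given such a function, an exhaustive search would decide condition (3) of Theorem 13. ∎

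Propositions 10 and 12 match layers exactly with solutions, so we can say more. An *equivalence element* is an element $e$ with $1'\le e$, $\breve e=e$ and $e\,;e=e$. Every representation interprets it as an equivalence relation.

**Theorem 16.** *For a set $W$ of integers $n\ge3$, the following are equivalent:*

1. *$W$ is recursively enumerable;*
2. *there is a finite symmetric integral relation algebra with an equivalence element $e$ such that $W$ is the set of sizes of the $e$-classes in its finite representations.*

*Proof.* Finite representations can be enumerated, so (2) implies (1).

For the converse, let $P(w,\bar x)$ define $W$. Apply the second and third steps of the proof of Theorem 13, but keep $w=w^{(1)}$ as a variable of $V$ instead of replacing it by a difference. Every integer is a difference of two integers that are at least $3$. Hence the values of $w$ in the solutions of the resulting system $\Sigma$ are exactly the elements of $W$.

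In $\mathfrak A_\Sigma$ let $e=\{V,\ V\setminus\{w\}\}$. It relates two points if they lie in the same layer and agree on all variables other than $w$, so it is an equivalence element. By Proposition 10, each $e$-class in a finite representation has size $|D_w|$ for its layer, and this number lies in $W$. By Proposition 12, every element of $W$ occurs in this way. ∎

### 4.3 Conclusion

Finite representability is undecidable even under the promise that the given algebra is representable. For the same reason, our reduction does not separate the finitely representable algebras from those with no representation at all. The reduction in [3] is conservative, meaning that it preserves both satisfiability and finite satisfiability. An analogue for relation algebras would unify Theorem 13 with the theorem of Hirsch and Hodkinson.

**Open Problem.** Is there a computable map from first-order sentences to finite relation algebras under which satisfiability corresponds to representability, and finite satisfiability to finite representability?
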